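# The multitransgression regulator in all weights: Dan's period conjecture and a uniform bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dan expressed the Beilinson regulator on $K_{2r-1}(\mathbb C)$ as an integral over a simplex of Hermitian metrics. He conjectured that, for metrics of rank one, this integral is the real period of the Hodge structure of the Grassmannian $r$-logarithm, and he announced the cases $r\le3$. We prove the identity for every $r$. We also prove that the integral is bounded by an explicit constant independent of the metrics, in every weight and rank. It follows that every real continuous cohomology class of a connected semisimple Lie group with finite centre is bounded.

## 1. Introduction

Throughout, $r\ge2$ and $n=2r-1$. The symbol $\pm$ denotes a sign depending only on the weight and on orientation conventions. The symbol $\operatorname{Alt}$ denotes the unnormalised alternating sum.

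Let $h_0,\dots,h_n$ be positive semidefinite Hermitian $N\times N$ matrices with positive definite sum. Put $h_t=\sum t_jh_j$ and
$$
I(h_0,\dots,h_n)=\int_{\Delta^n}\operatorname{Tr}(h_t^{-1}dh_t)^n,\qquad \mathrm{ch}_r=-\frac{(r-1)!}{2(2r-1)!}\,I .
$$
For $h_j=g_jg_j^*$, the function $\mathrm{ch}_r$ is Dan's cocycle on $GL_N(\mathbb C)$ for the Beilinson regulator [Dan, §§2–3]. It represents a nonzero multiple of the Borel class.

Call a tuple of vectors in an $m$-dimensional space *generic* if any $m$ of them are independent. Let $B_r$ be the variety of generic tuples $v=(v_0,\dots,v_n)$ in $\mathbb C^r$, and write $I(v)$ for the integral with $h_j=v_jv_j^*$. Dan's Theorem 4.1 expands $\mathrm{ch}_r(v)$ in determinants. His Conjecture 4.2 says that it is the maximal period of the real mixed Hodge structure of the Grassmannian polylogarithm.

### 1.1. The best previous results

**Periods.** Dan states the conjecture as a theorem for $r\le3$. Goncharov defined a single-valued Grassmannian polylogarithm $\mathcal L_r^G$ [G95, G05] and a multivalued one [G13]. Rojas [Ro] recently proved that $I(v)$ converges absolutely and that, in our normalisation,
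$$
I(v)=\pm\, r\tbinom{2r}{r}\mathcal L_r^G(v). \tag{1}
$$
Portner [Po] obtained a related identity for real configurations. Rojas explicitly leaves the identification with a Hodge period untreated. Goncharov and Zhao [GZ] asked whether $\mathcal L^G_r$ is motivic and settled the case $r=3$. The relation between Goncharov's two functions is recorded as unknown in [G13, §1.2] and in [Ro].

**Bounds.** It has been conjectured that all continuous cohomology classes of a connected semisimple Lie group with finite centre are bounded. The question goes back to Dupont [Du79]; see [Mo] and [BIMW, Conjecture 18.1]. The main known cases are:

- primary characteristic classes, and hence Hermitian groups [Gr, HO];
- the top degree [LS, BK], and a range of high degrees [LW];
- Borel classes of degrees 3 and 5, through the dilogarithm and trilogarithm cocycles [G95a], with the exact norm in degree 3 [BBI].

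To my knowledge, boundedness of the general Borel class was open.

### 1.2. New results

Let $\mathcal H_k$ be the $\mathbb Q$-vector space of classes of $k$-framed rational Hodge–Tate structures. It carries two maps, recalled in §4.1:

- the coproduct component $\nu:\mathcal H_k\to\mathcal H_{k-1}\otimes\mathbb C^*$, which computes the differential of a period;
- the maximal real period $\mathrm{sv}:\mathcal H_k\to\mathbb C$, which is the corner entry of $\overline P^{-1}P$ for a period matrix $P$.

A map from a smooth variety to $\mathcal H_k$ is *regular* if it is Zariski locally given by the fibres of a framed admissible variation.

Let $\langle l_0,\dots,l_k;m_0,\dots,m_k\rangle\in\mathcal H_k$ be the Aomoto class of the two simplices in $\mathbb P^k$ with these vertices. For $v=(p_1,\dots,p_r,q_1,\dots,q_r)\in B_r$ put
$$
\Lambda(v)=\frac1{r!^2}\operatorname{Alt}_{2r}\ \langle p_1,\dots,p_r;q_1,\dots,q_r\rangle\otimes\det(q_1,\dots,q_r).
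$$
Goncharov's multivalued Grassmannian $r$-logarithm is defined as the skew-symmetric primitive of the 1-form attached to $r!^2\Lambda$ [G13, §1.1]. Up to the factor $r!^2$, its Hodge structure is therefore the family $\mathcal G$ in the following theorem.

**Theorem A.** *For every $r\ge2$ there is a unique regular skew-symmetric map $\mathcal G:B_r\to\mathcal H_r$ with $\nu\mathcal G=\Lambda$. It is an explicit rational combination of Aomoto classes, given in (10). Its maximal real period satisfies*
$$
I(v)=\pm(2r-1)\,\mathrm{sv}\,\mathcal G(v),\qquad\text{that is,}\qquad \mathrm{ch}_r(v)=\pm\frac{(r-1)!}{2(2r-2)!}\,\mathrm{sv}\,\mathcal G(v).
$$

Dan's note refers to [G95] without spelling out the Hodge structure, its framing or the real period. Theorem A is his conjecture with the definitions above, the rational factor being a normalisation of the framing. The period $\mathrm{sv}$ cannot be replaced by the Lie period: by [GZ], the latter already differs from $\mathcal L_3^G$ by products of logarithms.

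Combining Theorem A with (1) gives
$$\mathrm{sv}\,\mathcal G=\pm2\tbinom{2r-2}{r-1}\mathcal L_r^G.$$
This is the relation between Goncharov's two functions.

**Theorem B.** *Let $N\ge r\ge2$. For all positive semidefinite $h_0,\dots,h_n$ with positive definite sum,*
$$
\int_{\Delta^n}\bigl|\operatorname{Tr}(h_t^{-1}dh_t)^{2r-1}\bigr|\ \le\ (2r-1)(2\pi)^r\left(\frac12\binom Nr^2\right)^{\frac{2r-1}{2r-2}} .
$$
*In particular, Dan's regulator cocycle and the Borel class of degree $2r-1$ of $GL_N(\mathbb C)$ are bounded.*

**Theorem C.** *For every connected semisimple Lie group $G$ with finite centre, the comparison map $H^*_{cb}(G;\mathbb R)\to H^*_c(G;\mathbb R)$ is surjective in every degree.*

The constant in Theorem B is not claimed to be optimal, and injectivity of the comparison map is not addressed.

All three theorems rest on one identity: Dan's *integrand* is an average of winding numbers of amoebas (Proposition 3.1). Winding numbers are integers, so the isoperimetric inequality controls their $L^1$ norms.

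## 2. The winding function of an amoeba

Let $\mathbb T=(\mathbb C^*)^n\subset\mathbb P^n$, with $z_0=1$. Consider the proper map
$$
\operatorname{Log}:\mathbb T\to\mathbb R^n,\qquad x_j=\log|z_j|^2 .
$$
A subvariety of complex dimension $r-1$ has real dimension $n-1$. Its image is thus a possibly degenerate hypersurface in $\mathbb R^n$.

**Lemma 2.1.** *Let $Y\subset\mathbb T$ be a closed algebraic subset, empty or of pure dimension $r-1$, of degree at most $\delta$. There is a unique $w_Y\in L^1(\mathbb R^n)$ such that*
$$
\int_Y\operatorname{Log}^*\xi=\int_{\mathbb R^n}w_Y\,d\xi \tag{2}
$$
*for every smooth compactly supported $(n-1)$-form $\xi$. It is integer valued, and*
$$
\|w_Y\|_1\le(2\pi)^n(\delta^2/2)^{n/(n-1)} .
$$

*Proof.* Equation (2) determines $w_Y$ up to a constant, which proves uniqueness in $L^1$.

*Step 1: area.* We claim that, for each $j$,
$$
\int_Y\Bigl|\bigwedge_{l\ne j}dx_l\Bigr|\le(2\pi)^{n-1}\delta^2. \tag{3}
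$$
This is the known volume estimate for amoebas of half-dimensional varieties (see [MN, Mi]). We include its proof.

Put $\psi_l=\arg(z_l/\bar z_l)$. The complex structure $J$ on $Y_{\rm reg}$ satisfies $d\psi_l\circ J=dx_l$ and $\det J=1$. Hence $\bigwedge_{l\ne j}dx_l=\bigwedge_{l\ne j}d\psi_l$ on $Y_{\rm reg}$. By the area formula, it suffices to show that each fibre of
$$
q:Y_{\rm reg}\to(S^1)^{n-1},\qquad q(z)=(z_l/\bar z_l)_{l\ne j},
$$
contains at most $\delta^2$ points at which $dq$ is invertible.

Let $z$ be such a point, with $q(z)=u$, and let $Y^c$ be the complex conjugate variety. Then $(z,\bar z)$ lies in the linear section
$$
\{(z,\zeta)\in Y\times Y^c:\ z_l=u_l\zeta_l\ \text{ for } l\ne j\}.
$$
The differential of $(z_l/\zeta_l)_{l\ne j}$ at $(z,\bar z)$ is the complexification of $dq$. So $(z,\bar z)$ is an isolated point of this section. The variety $Y\times Y^c\subset\mathbb C^{2n}$ has degree at most $\delta^2$, and Bézout's inequality [Fu, §12.3] gives (3).

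*Step 2: enclosed volume.* Integration over $Y$ is a closed locally integral current. Since $\operatorname{Log}$ is proper, $\operatorname{Log}_*[Y]$ is a closed locally integral current of codimension one in $\mathbb R^n$. Such a current is the boundary of the $n$-current defined by an integer-valued function $w\in BV_{\rm loc}(\mathbb R^n)$ [Fe, 4.5.17]. This is (2). By (3),
$$|D_jw|(\mathbb R^n)\le(2\pi)^{n-1}\delta^2 .$$

A function of finite total variation on $\mathbb R^n$ lies in $L^{n/(n-1)}$ after subtracting a constant [AFP, Theorem 3.47]. Here the constant must be an integer, and we subtract it. Integrality and the Gagliardo–Nirenberg inequality now give
$$
\int|w|\le\int|w|^{n/(n-1)}\le\prod_{j=1}^n\Bigl(\tfrac12|D_jw|(\mathbb R^n)\Bigr)^{1/(n-1)}\le(2\pi)^n(\delta^2/2)^{n/(n-1)} .
$$
The middle inequality passes from test functions to $w$ by cutting off at radius $R$ and mollifying. The cutoff error tends to zero by Hölder's inequality, since the gradients of the cutoffs have constant $L^n$ norm and their supports go to infinity. ∎

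## 3. Dan's integrand as an average

The form $\operatorname{Tr}(h^{-1}dh)^n$ is unchanged when $h$ is multiplied by a positive function. Indeed, let $a$ be a matrix of 1-forms and $\lambda$ a scalar 1-form. Then $(a+\lambda)^2=a^2$, and $\operatorname{Tr}a^{2k}=0$ for $k\ge1$.

We may therefore use the coordinates $x_j=\log(t_j/t_0)$ on the open simplex and replace $h_t$ by $h(x)=h_0+\sum_{j\ge1}e^{x_j}h_j$. The integrand becomes $\rho(x)\,dx_1\wedge\dots\wedge dx_n$, where
$$
\rho=\operatorname{Alt}_n\operatorname{Tr}(X_1\cdots X_n),\qquad X_j=e^{x_j}h(x)^{-1}h_j .
$$

Write $h_j=A_j^*A_j$, where $A_j$ has $N$ columns. Let $A(z)$ be the $Q\times N$ matrix obtained by stacking $z_0A_0,\dots,z_nA_n$. We may assume $Q>N$. Then $A(z)^*A(z)=h(\operatorname{Log}z)$.

Put $m=N-r+1$. For $g\in U(Q)$, let $g'$ consist of the first $m$ rows of $g$, and set
$$
Y_g=\{z\in\mathbb T:\operatorname{rank}g'A(z)<m\}.
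$$
Let $dg$ be the Haar probability measure.

**Proposition 3.1.** *Assume that $\sum_{j\ne1}h_j$ is positive definite. For almost every $g$, the set $Y_g$ is empty or of pure dimension $r-1$, and has degree at most $\binom Nr$. For every $\varphi\in C_c^\infty(\mathbb R^n)$,*
$$
\kappa\int\rho\,\varphi\,dx=\int_{U(Q)}\Bigl(\int w_{Y_g}\,\varphi\,dx\Bigr)dg,\qquad \kappa=\pm\frac{(2\pi i)^{r-1}}{2r-1}. \tag{4}
$$

*Proof.* *Step 1: degeneracy loci.* Let $\Gamma$ be the Grassmannian of $N$-planes in $\mathbb C^Q$, with tautological Hermitian bundle $E$. Define $\phi:\mathbb T\to\Gamma$ by $\phi(z)=\operatorname{im}A(z)$. The Schubert variety
$$
\Sigma_g=\{V:\operatorname{rank}(g'|_V)<m\}=g^{-1}\Sigma_1
$$
has codimension $r$ and class $c_r(E^*)$. We have $Y_g=\phi^{-1}\Sigma_g$.

The group $U(Q)$ is Zariski dense in $GL_Q(\mathbb C)$. So by Kleiman's transversality theorem, for almost every $g$:

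- $Y_g$ is empty or of pure codimension $r$;
- $\phi$ is transverse to the smooth locus of $\Sigma_g$;
- the preimage of the singular locus of $\Sigma_g$ has dimension less than $r-1$.

Moreover, $Y_g$ is the preimage under an affine linear map of the variety of $m\times N$ matrices of rank less than $m$. That variety has degree $\binom N{m-1}=\binom Nr$. The degree bound follows from Bézout's inequality.

*Step 2: a Crofton formula.* Let $c_r$ be the $r$-th Chern form of $E^*$. We use the classical identity
$$
\int_{\mathbb T}\phi^*c_r\wedge\zeta=\int_{U(Q)}\Bigl(\int_{Y_g}\zeta\Bigr)dg \tag{5}
$$
for smooth compactly supported $(n-1)$-forms $\zeta$.

To prove it, consider the incidence manifold $\{(g,V):V\in(\Sigma_g)_{\rm reg}\}$. It is a homogeneous fibre bundle over $\Gamma$ whose fibres have finite volume. Integrating the Haar form along the fibres gives an invariant $2r$-form $\gamma$ on $\Gamma$. Fibre integration commutes with pullback, so Fubini's theorem gives (5) with $\gamma$ in place of $c_r$.

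Apply the same formula to the identity map of $\Gamma$ and closed test forms. It shows that $\gamma$ represents the class of $\Sigma_1$. On a compact symmetric space, invariant forms are closed and are determined by their cohomology classes. Hence $\gamma=c_r$.

*Step 3: transgression.* The matrix $A(z)$ trivialises $\phi^*E$. In this frame the Chern connection is
$$
\theta=h^{-1}\partial h=\sum_{j=1}^nX_j\,\frac{dz_j}{z_j}.
$$
Let $F=d\theta+\theta^2$. The total Chern form of $\phi^*E^*$ is $\det(1+F/2\pi i)$. Also $\operatorname{Tr}F^k=d\,\mathrm{CS}_k$, where
$$
\mathrm{CS}_k=k\int_0^1\operatorname{Tr}\bigl(\theta\,(s\,d\theta+s^2\theta^2)^{k-1}\bigr)ds .
$$
By Newton's identities, $\phi^*c_r=d\eta$ with
$$
\eta=\frac{(-1)^{r-1}}{r(2\pi i)^r}\,\mathrm{CS}_r+\eta',
$$
where every term of $\eta'$ has a factor $\operatorname{Tr}F^k$ with $k\ge1$.

On the compact torus $T_x=\operatorname{Log}^{-1}(x)$, the form $\theta=i\sum X_j(x)\,d\arg z_j$ has constant coefficients. So on $T_x$ we have $d\theta=0$ and $\operatorname{Tr}F^k=\operatorname{Tr}\theta^{2k}=0$. Thus $\eta'$ restricts to zero, and $\mathrm{CS}_r$ restricts to $\frac rn\operatorname{Tr}\theta^n$. Therefore
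$$
\int_{T_x}\eta=\frac{(-1)^{r-1}}{n}(2\pi i)^{n-r}\rho(x).
$$
Take $\zeta=\operatorname{Log}^*\xi$ in (5). Apply Stokes' theorem on the left and (2) on the right. This gives (4) whenever $\varphi\,dx=d\xi$ with $\xi$ compactly supported, that is, whenever $\int\varphi=0$.

*Step 4: arbitrary test functions.* Apply Step 3 to $\varphi-\varphi_R$, where $\varphi_R(x)=\varphi(x_1+R,x_2,\dots,x_n)$, and let $R\to+\infty$.

The matrices $h^{1/2}X_jh^{-1/2}$ are Hermitian and lie between $0$ and $1$. By hypothesis, the one with $j=1$ tends to $0$ as $x_1\to-\infty$, locally uniformly in the other variables. Hence $\int\rho\varphi_R\to0$.

By Lemma 2.1, $\int w_{Y_g}\varphi_R\to0$ for almost every $g$, and $\int w_{Y_g}(\varphi-\varphi_R)$ is bounded independently of $g$ and $R$. Dominated convergence gives (4), including the measurability of its inner integral. ∎

**Proof of Theorem B.** If all $h_j$ are positive definite, then (4) and Lemma 2.1 give
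$$
\|\rho\|_1\le|\kappa|^{-1}(2\pi)^n\Bigl(\tfrac12\tbinom Nr^2\Bigr)^{n/(n-1)} .
$$
This is the stated bound. In general, replace $h_j$ by $h_j+\epsilon\cdot1$, let $\epsilon\to0$, and use Fatou's lemma.

The form $\operatorname{Tr}(h^{-1}dh)^n$ is the invariant Borel form on $GL_N(\mathbb C)/U(N)$, the space of positive definite matrices. Affine simplices in this space are equivariant, compatible with faces, and smooth in their vertices. So $(g_j)\mapsto I(g_jg_j^*)$ is a continuous cocycle representing the class of that form under the van Est isomorphism [Du76]. We have just shown that this cocycle is bounded. ∎

For $v\in B_r$ put $Y(v)=\{z\in\mathbb T:\sum z_jv_j=0\}$.

**Corollary 3.2.** $\displaystyle I(v)=\pm(2r-1)(2\pi i)^{1-r}\int_{\mathbb R^n}w_{Y(v)}\,dx$.

*Proof.* Take $N=r$ and $A_j=v_j^*$. Then $m=1$ and $Y_g=\{\sum g'_jz_j\bar v_j=0\}$. For almost every $g$, this is a translate in $\mathbb T$ of the complex conjugate of $Y(v)$.

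Translating a variety translates its winding function. Conjugation preserves $\operatorname{Log}$ and multiplies the orientation by $(-1)^{r-1}$. Now let $\varphi$ increase to $1$ in (4). ∎

## 4. The Grassmannian Hodge structure

### 4.1. Background

A $k$-framed Hodge–Tate structure is a triple $(H,e,f)$ with $e:\mathbb Q(-k)\to\mathrm{gr}^W_{2k}H$ and $f:\mathrm{gr}_0^WH\to\mathbb Q(0)$. Its class in $\mathcal H_k$ is the corresponding Tannakian matrix coefficient [BGSV]. The class vanishes exactly when $f$ kills $\mathrm{gr}^W_0$ of the substructure generated by $e$. We have
$$
\nu(H,e,f)=\sum_b(H,b,f)\otimes\lambda_b .
$$
Here $b$ runs over a basis of $\mathrm{gr}^W_{2k-2}H$, and $\lambda_b\in\mathbb C^*\otimes\mathbb Q$ is the Kummer extension class between $e$ and $b$.

There is a canonical grading $H_{\mathbb C}=\bigoplus_pF^p\cap W_{2p}$. Use it to lift the de Rham generator of $e$ to a vector $\tilde e$, and to extend $f$ to a functional $\tilde f$. Define
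$$
\mathrm{sv}(H,e,f)=\overline{\tilde f\bigl(\overline{\tilde e}\bigr)} .
$$
This is linear on $\mathcal H_k$ and depends only on the framed real Hodge structure. For the Kummer class of $x$ it equals $\log|x|^2$.

Let $(l_0,\dots,l_k,m_0,\dots,m_k)$ be generic in $\mathbb C^{k+1}$. Let $L,M\subset\mathbb P^k$ be the unions of the face hyperplanes of the two simplices. If $y_0,\dots,y_k$ are the coordinates dual to the $l_i$, put $\omega_L=\bigwedge_{i\ge1}d\log(y_i/y_0)$. Define $\omega_M$ likewise.

The Aomoto class $\langle l;m\rangle$ is the class of $H^k(\mathbb P^k\setminus L,\,M\setminus L)$, framed by $\omega_L$ and, through Poincaré duality, by $\omega_M$. It is a regular, projectively invariant function of the vertices. A vertical bar, as in $(a|u)$ or $\langle a|l;m\rangle$, means projection to the quotient by the vectors to its left.

We use three known facts.

**(F1) Additivity** [BGSV; G13, §2.1]. The class $\langle l;m\rangle$ is skew-symmetric in $l$ and in $m$. For generic vectors in $\mathbb C^{k+1}$ and $\mathbb C^{k+2}$ respectively,
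$$
\sum_{i=0}^{k+1}(-1)^i\langle l_0,..,\widehat{l_i},..,l_{k+1};m\rangle=0,\qquad
\sum_{i=0}^{k+1}(-1)^i\langle l_i|l_0,..,\widehat{l_i},..,l_{k+1};m\rangle=0 .
$$
These relations are called additivity and dual additivity. They also hold in the second argument. Each reflects a linear relation among the framing forms.

**(F2) Coproduct** [BGSV; G13, §2.1]. With a suitable sign of the framing in each weight, for $k\ge2$,
$$
\nu\langle l;m\rangle=\sum_{i,j=0}^k(-1)^{i+j}\langle l_i|l_0,..,\widehat{l_i},..,l_k;m_0,..,\widehat{m_j},..,m_k\rangle\otimes\det(l_i,m_0,..,\widehat{m_j},..,m_k).
$$
In every weight, including $k=2$, this is the normalisation that gives the differential of the Aomoto polylogarithm.

**(F3) Real period** (Brown–Dupont [BD]). We have
$$
\mathrm{sv}\langle l;m\rangle=\pm(2\pi i)^{-k}\int_{\mathbb P^k(\mathbb C)}\omega_L\wedge\overline{\omega_M},
$$
and the integral converges absolutely.

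Note that $\Lambda$ does not depend on the volume form used to define $\det$, because $\operatorname{Alt}_{2r}\langle p;q\rangle=0$. To see this, choose a generic auxiliary vector $o$. By additivity, $\langle p;q\rangle$ is a signed sum of the classes $\langle p;o,q_1,..,\widehat{q_j},..,q_r\rangle$. Alternation over $p_1,\dots,p_r,q_j$ kills the $j$-th class, again by additivity. Thus $\Lambda$, like $I$, is $GL_r$-invariant and skew-symmetric.

We also need the following form of the standard rigidity principle.

**Lemma 4.1.** *Let $Z$ be smooth and irreducible, and let $\mathcal F:Z\to\mathcal H_k$ be regular, with $k\ge2$. If $\nu\mathcal F$ is constant, then $\mathcal F$ is constant.*

*Proof.* Subtracting one value of $\mathcal F$, we may assume $\nu\mathcal F=0$. Since nonempty Zariski open sets meet, we may assume that $\mathcal F$ is given by one variation $(H,e,f)$. Replace $H$ by $W_{2k}H/W_{-1}H$.

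Trivialise the local system on the universal cover of $Z$. A rational subspace is a Hodge substructure at a point exactly when it is stable under the canonical grading there. This is a closed analytic condition, and there are countably many rational subspaces. So at a very general point, every substructure is a substructure at all points of the cover.

At such a point, take the largest substructure $H'$ with $f(W_0H')=0$. It does not depend on the very general point, so it is monodromy invariant and defines a subvariation. Replace $H$ by $H/H'$.

Now, at very general points, the classes $(H,b,f)\in\mathcal H_{k-1}$ are linearly independent. Since $\nu\mathcal F=0$, each local holomorphic function $\log\lambda_b$ takes values in $2\pi i\,\mathbb Q$ at these points. By Baire's theorem it is constant.

By Griffiths transversality, $\nabla\tilde e$ takes values in $F^{k-1}\cap W_{2k-2}\cong\mathrm{gr}^W_{2k-2}H_{\mathbb C}$. Its coordinates there are the forms $d\log\lambda_b$, so $\tilde e$ is a global flat section. By the theorem of the fixed part [SZ], the monodromy invariants of an admissible variation form a constant subvariation. Its complexification contains $\tilde e$, so this constant subvariation represents $\mathcal F$. ∎

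### 4.2. A difference formula

Let $(a,b,u_0,\dots,u_n)$ be generic in $\mathbb C^{r+1}$. Write $u=(p_1,\dots,p_r,q_1,\dots,q_r)$ and define
$$
D(a,b;u)=\frac1{r!^2}\operatorname{Alt}_{2r}\langle a,p_1,\dots,p_r;\,b,q_1,\dots,q_r\rangle\in\mathcal H_r ,
$$
where the alternation is over $u$.

**Proposition 4.2.** *We have*
$$
\nu D(a,b;u)=\Lambda(a|u)-\Lambda(b|u), \tag{6}
$$
$$
\mathrm{sv}\,D(a,b;u)=\pm\frac{I(a|u)-I(b|u)}{2r-1}. \tag{7}
$$

*Proof of (6).* Put $p'=(p_2,\dots,p_r)$ and $q'=(q_2,\dots,q_r)$. In (F2), all indices $i\ge1$ contribute equally after alternation, and so do all $j\ge1$. Hence $r!^2\nu D$ is the alternation of
$$
\begin{aligned}
&\langle a|p;q\rangle\otimes\det(a,q)\\
-{}&r\,\langle a|p;b,q'\rangle\otimes\det(a,b,q')\\
-{}&r\,\langle p_1|a,p';q\rangle\otimes\det(p_1,q)\\
+{}&r^2\langle p_1|a,p';b,q'\rangle\otimes\det(p_1,b,q').
\end{aligned}
$$
As elements of $\mathbb C^*\otimes\mathbb Q$, the determinants are symmetric in their arguments.

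The first line gives $r!^2\Lambda(a|u)$. The second vanishes on alternating over $p_1,\dots,p_r,q_1$, by additivity in the first argument. The third vanishes on alternating over $p_1,q_1,\dots,q_r$, by dual additivity in the second argument.

In the fourth line we make two replacements under the alternation:
$$
r^2\langle p_1|a,p';b,q'\rangle\ \leadsto\ r\langle p_1|q_1,p';b,q'\rangle\ \leadsto\ \langle b|q_1,p';p_1,q'\rangle .
$$
The first is additivity in the first argument for $(a,q_1,p')$, alternated over $(q_1,p')$. The second is dual additivity in the second argument for $(b,p_1,q')$, alternated over $(p_1,q')$. Neither alternation changes $\det(p_1,b,q')$. Finally, exchanging $p_1$ and $q_1$ shows that this line gives $-r!^2\Lambda(b|u)$.

*Proof of (7).* Consider the $(r+1)$-dimensional space of relations
$$
W=\Bigl\{(z_0,\dots,z_n,\alpha,\beta):\ \sum z_ju_j+\alpha a+\beta b=0\Bigr\}.
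$$
For each $r$-element subset $K\subset\{0,\dots,n\}$, genericity gives an isomorphism
$$
W\to\mathbb C^{r+1},\qquad(z,\alpha,\beta)\mapsto\alpha a+\sum_{j\in K}z_ju_j=-\beta b-\sum_{j\notin K}z_ju_j .
$$
It pulls back the forms of the simplices $(a,u_K)$ and $(b,u_{K^c})$ to $\bigwedge_{j\in K}d\log(z_j/\alpha)$ and $\bigwedge_{j\notin K}d\log(z_j/\beta)$. Summing (F3) over $K$ with the shuffle signs gives
$$
\mathrm{sv}\,D=\pm(2\pi i)^{-r}\int_{\mathbb P(W)}\Omega,\qquad
\Omega=\bigwedge_{j=0}^n\Bigl(d\log\frac{z_j}\alpha+\overline{d\log\frac{z_j}\beta}\Bigr), \tag{8}
$$
and $\Omega$ is absolutely integrable.

Let $P^\circ\subset\mathbb P(W)$ be the set where all $z_j\ne0$, and normalise $z_0=1$. The coordinates $z_j$ embed $P^\circ$ as a closed smooth subvariety of $\mathbb T$, of real dimension $n+1$. The functions $\alpha$ and $\beta$ are regular on $P^\circ$, with divisors $Y(b|u)$ and $Y(a|u)$ respectively.

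Subtracting the factor $j=0$ of $\Omega$ from the other factors gives
$$
\Omega=-\bigl(d\log|\alpha\beta|+i\,d\arg(\alpha/\beta)\bigr)\wedge dx_1\wedge\dots\wedge dx_n .
$$
By Sard's theorem, for almost every $x$ the fibre $C_x=P^\circ\cap\operatorname{Log}^{-1}(x)$ is a compact oriented 1-manifold without boundary that avoids both divisors. The integral of $d\log|\alpha\beta|$ over $C_x$ is zero. Put
$$
\mu(x)=\frac1{2\pi}\int_{C_x}d\arg(\alpha/\beta).
$$
By Fubini's theorem, $\mu\in L^1(\mathbb R^n)$ and $\int\Omega=\pm2\pi i\int\mu\,dx$.

As currents on $P^\circ$, we have $d\bigl[\tfrac1{2\pi}d\arg(\alpha/\beta)\bigr]=[\operatorname{div}(\alpha/\beta)]$. Test this against $\operatorname{Log}^*\xi$, with $\xi$ compactly supported. We obtain
$$
\int\mu\,d\xi=\pm\Bigl(\int_{Y(a|u)}-\int_{Y(b|u)}\Bigr)\operatorname{Log}^*\xi .
$$
By (2), the integrable functions $\mu$ and $\pm(w_{Y(a|u)}-w_{Y(b|u)})$ have the same distributional derivatives. They are therefore equal. Now (8) and Corollary 3.2 give (7). ∎

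### 4.3. Proof of Theorem A

*Uniqueness.* The difference of two solutions is constant by Lemma 4.1. It is also skew-symmetric, so it is zero.

*Construction.* Let $\varepsilon=(\varepsilon_0,\dots,\varepsilon_n)$ be the standard basis of $\mathbb C^{2r}$. Let $c=(c_1,\dots,c_r)$ and $c'=(c_{r+1},\dots,c_{2r})$ be such that $(\varepsilon,c,c')$ is generic. Put
$$
S(c,c')=\sum_{j=1}^rD(c_{j+1},\dots,c_{j+r-1}\,|\,c_j,c_{j+r};\varepsilon).
$$
Formulas (6) and (7) telescope to
$$
\nu S=\Lambda(c|\varepsilon)-\Lambda(c'|\varepsilon),\qquad
\mathrm{sv}\,S=\pm\frac{I(c|\varepsilon)-I(c'|\varepsilon)}{2r-1}. \tag{9}
$$

For $v\in B_r$, let $R_v\subset\mathbb C^{2r}$ be the kernel of $\varepsilon_j\mapsto v_j$. Let $Z_v\subset R_v^{\,r}\times(\mathbb C^{2r})^r$ consist of the pairs $(c,c')$ such that $(\varepsilon,c,\tau c')$ is generic for every permutation matrix $\tau$.

This condition says that all square minors of the matrices $(c,\tau c')$ are nonzero. Since $v$ is generic, $R_v$ projects isomorphically onto any $r$ coordinates. Hence no such minor vanishes identically, and $Z_v$ is a nonempty Zariski open subset of a vector space.

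For $(c,c')\in Z_v$, the configuration $(c|\varepsilon)$ is isomorphic to $v$. Define
$$
\mathcal G(v)=\frac1{(2r)!}\sum_{\tau\in S_{2r}}S(c,\tau c'). \tag{10}
$$
The configuration $(\tau c'|\varepsilon)$ is the corresponding permutation of $(c'|\varepsilon)$. By skew-symmetry, the second terms in (9) cancel in the sum over $\tau$. Thus
$$
\nu\mathcal G(v)=\Lambda(v),\qquad \mathrm{sv}\,\mathcal G(v)=\pm\frac{I(v)}{2r-1}.
$$

By Lemma 4.1 applied on $Z_v$, the class (10) does not depend on $(c,c')$. The sets $Z_v$ form an open subset of a vector bundle over $B_r$ that meets every fibre. This subset has Zariski local sections, so $\mathcal G$ is regular. Finally, $S(\sigma c,\sigma c')=\operatorname{sgn}(\sigma)S(c,c')$ for every permutation matrix $\sigma$, so $\mathcal G$ is skew-symmetric. ∎

*Example.* Let $r=2$, and let $z$ be the cross-ratio. Then $\Lambda=\pm\bigl(z\otimes(1-z)-(1-z)\otimes z\bigr)$, which corresponds to $\pm\bigl(2\,\mathrm{Li}_2(z)+\log z\log(1-z)\bigr)$. Its real period is $\pm4i\mathcal D(z)$, where $\mathcal D$ is the Bloch–Wigner function. On the other side, $\operatorname{Tr}(h^{-1}dh)^3$ is $\pm12i$ times the hyperbolic volume form, so $I=\pm12i\mathcal D(z)$. This agrees with the factor $2r-1=3$.

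## 5. Proof of Theorem C

Passing to the quotient by a compact normal subgroup changes neither $H_c^*$ nor $H^*_{cb}$. So we may assume that $G$ has no compact factors and lies in its simply connected complexification $G_{\mathbb C}$. We may also use complex coefficients. The bounded classes form a subalgebra of $H_c^*(G)$, so it suffices to bound a set of generators.

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be a Cartan decomposition, with involution $\sigma$ and maximal compact subgroup $K$. Let $U\subset G_{\mathbb C}$ be the compact form with Lie algebra $\mathfrak k\oplus i\mathfrak p$. The van Est isomorphism and compact duality identify the algebras
$$
H_c^*(G;\mathbb C)\cong\bigl({\textstyle\bigwedge}\mathfrak p_{\mathbb C}^*\bigr)^K\cong H^*(U/K;\mathbb C).
$$
Let $\mathcal C$ be the subalgebra of characteristic classes of the $K$-bundle $\varpi:U\to U/K$. Write $H^*(U)=\bigwedge\mathcal P$, where $\mathcal P$ is the space of primitive classes. We use three known results.

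1. **Characteristic classes are bounded.** The algebra $\mathcal C$ corresponds to the image of $H^*(BG)\to H^*_c(G)$, and this image consists of bounded classes. This is Gromov's theorem [Gr] in the continuous form given by Hartnick and Ott [HO].

2. **Cartan's theorem for symmetric pairs** [GHV, Chapters X–XI]. The kernel of $\varpi^*$ is the ideal generated by $\mathcal C^{>0}$. The image of $\varpi^*$ is $\bigwedge\mathcal P^-$, where $\mathcal P^-$ is the $(-1)$-eigenspace of $\sigma^*$.

3. **Primitive classes are traces.** The space $\mathcal P$ is spanned by the forms $\operatorname{Tr}(\pi^{-1}d\pi)^{2r-1}$, where $r\ge2$ and $\pi$ is a finite-dimensional unitary representation of $U$. Indeed, the polynomials $\operatorname{Tr}\pi(X)^r$ span the invariant polynomials [Hu, §23.1], and transgression maps these onto $\mathcal P$ [GHV, Chapter VI].

Let $\iota:U/K\to U$ be the Cartan map $uK\mapsto u\,\sigma(u)^{-1}$. For $y\in\mathcal P^-$, primitivity gives
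$$\varpi^*\iota^*y=y-\sigma^*y=2y.$$
By result 2 and induction on the degree, $\mathcal C$ and $\iota^*\mathcal P$ generate $H^*(U/K)$.

The map $\iota$ pulls bi-invariant forms back to invariant forms. Its differential at the base point is twice the inclusion of $i\mathfrak p$. By result 3, the space $\iota^*\mathcal P$ is therefore spanned by the elements
$$
(X_1,\dots,X_{2r-1})\longmapsto 2^{2r-1}\operatorname{Alt}\operatorname{Tr}\bigl(\pi(X_1)\cdots\pi(X_{2r-1})\bigr) \tag{11}
$$
of $(\bigwedge\mathfrak p_{\mathbb C}^*)^K$.

Extend $\pi$ to a homomorphism $G_{\mathbb C}\to GL_N(\mathbb C)$. Adding trivial summands, we may assume $N\ge r$. Then (11) is the value at the base point of the pullback of $\operatorname{Tr}(h^{-1}dh)^{2r-1}$ under the equivariant map
$$
G/K\to GL_N(\mathbb C)/U(N),\qquad gK\mapsto\pi(g)\pi(g)^* .
$$
By naturality of the van Est isomorphism, its class is the pullback of a Borel class. It is bounded by Theorem B. Together with result 1, this shows that $H_c^*(G)$ is generated by bounded classes. ∎
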